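\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\ini}{^{\mathrm{in}}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\numberwithin{equation}{section}

\begin{document}

\title{Instability of magnetostatic equilibria for the non-resistive MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth non-constant solution $B$ of the stationary Euler equations on $\T^3$, of any size, is a nonlinearly unstable equilibrium of the viscous non-resistive MHD equations. So is $B=0$. The perturbations are arbitrarily small in $C^\infty$ and preserve the mean field. Unless $B$ is a Beltrami field, there are open sets of data accumulating at $B$ in which the generic solution either blows up in finite time or is unbounded in $C^{3,\alpha}$. The same alternative holds for a generic magnetic field with an elliptic closed line. The proof rests on an obstruction to Moffatt's magnetic relaxation that requires no bound on the Lagrangian flow.
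\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the viscous, non-resistive magnetohydrodynamic system on $\T^3=\R^3/2\pi\Z^3$,
\begin{equation}\label{MHD}\tag{MHD}
\begin{cases}
\partial_tu+\mathbb P(u\cdot\nabla)u-\Delta u=\mathbb P(b\cdot\nabla)b,\\
\partial_tb+(u\cdot\nabla)b=(b\cdot\nabla)u,\\
\dive u=\dive b=0,\qquad (u,b)|_{t=0}=(u\ini,b\ini),
\end{cases}
\end{equation}
where $\mathbb P$ is the Leray projector. For $h\in\R^3$, let $\X_h$ be the space of smooth divergence-free fields with mean $h$, with the $C^\infty$ topology. A property is \emph{generic} in an open subset of $\X_h$ if it holds on a residual subset of it. Data in $\X_0\times\X_h$ generate a unique smooth solution, which stays in this space, on a maximal interval $[0,T^*)$; see \cite{FMRR}.

The pair $(0,B)$ is a steady state exactly when $B$ solves the stationary Euler equations
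\begin{equation}\label{MHS}\tag{MHS}
\curl B\times B=\nabla p,\qquad \dive B=0.
\end{equation}
We call a $C^1$ solution of \eqref{MHS} an \emph{equilibrium}. A \emph{Beltrami field} is a non-zero solution of $\curl B=\lambda B$ with constant $\lambda\neq0$.

\subsection{Stability}
Most known stability results concern constant fields. They hold on $\R^3$ \cite{AZ}, and on $\T^3$ either under symmetry assumptions \cite{PZZ} or when the field is Diophantine \cite{CZZ,XJL}. In two dimensions, Cai, Han and Zhao \cite{CHZ} recently proved the stability of non-vanishing sheared fields.

Ciampa and Luc\`a \cite{CL} showed that every small regular equilibrium on $\T^3$ attracts an infinite-dimensional family of solutions. They left open whether such an equilibrium is stable, even when $B=0$. We answer this question for $B=0$ and for all smooth non-constant equilibria.

\subsection{Magnetic relaxation}
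Let $\Psi_t$ be the flow of $u$. Solutions of \eqref{MHD} satisfy
\begin{equation}\label{basic}
b(t)=(\Psi_t)_*b\ini,\qquad \frac{d}{dt}\big(\|u\|_{L^2}^2+\|b\|_{L^2}^2\big)=-2\|\nabla u\|_{L^2}^2 .
\end{equation}
Following Arnold (see \cite{AK}), Moffatt \cite{Mof} proposed to obtain equilibria of prescribed topology as limits of $b(t)$. A simpler model for the same purpose is
\begin{equation}\label{MRE}\tag{MRE}
\partial_tb+(u\cdot\nabla)b=(b\cdot\nabla)u,\qquad (-\Delta)^\gamma u=\mathbb P(b\cdot\nabla)b,
\end{equation}
with $\gamma\ge0$ and $u$ of zero mean. It is globally well posed for $\gamma>5/2$ by Beekie, Friedlander and Vicol \cite{BFV}.

The arguments of Grad \cite{Grad} and Parker \cite{Par} suggest that the relaxed state is usually not smooth. Cieliebak and Volkov \cite{CV} found fields that are not conjugate to any equilibrium. Enciso and Peralta-Salas \cite{EP}, whose work is the closest to ours, found a locally generic set of such fields in axisymmetric solid tori. On the other hand, push-forwards of any smooth field converge in a low H\"older norm to a weak solution of \eqref{MHS} \cite{EPP}.

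An obstruction to conjugacy does not by itself constrain the evolution. The identity \eqref{basic} only makes $u$ square integrable in time, so $\Psi_t$ may degenerate while $b(t)$ converges smoothly. The limit then need not be conjugate to $b\ini$. This is the main difficulty we have to overcome.

\subsection{Main results}
We use a weak notion of stability, which allows any loss of derivatives.

\begin{defn}
An equilibrium $B\in\X_h$ is \emph{stable} if for all $m\in\mathbb N$ and $\delta>0$ there is a neighborhood of $(0,B)$ in $\X_0\times\X_h$ whose elements generate global solutions with $\sup_t\|b(t)-B\|_{C^m}\le\delta$.
\end{defn}

\begin{thm}\label{T1}
Let $B\in\X_h$ be an equilibrium which is not a constant vector with rationally independent components. Then $B$ is unstable.

More precisely, there are $m\in\mathbb N$ and $\delta>0$ such that every neighborhood of $B$ in $\X_h$ contains a non-empty open set $\cU$ with the following property. For generic $b\ini\in\cU$ and every $u\ini\in\X_0$, either $T^*<\infty$ or
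\begin{equation}\label{weak}
\sup_{t\ge0}\|b(t)-B\|_{C^m}>\delta .
\end{equation}
If $B$ is not a Beltrami field, \eqref{weak} can be replaced by
\begin{equation}\label{strong}
\sup_{t\ge0}\|b(t)\|_{C^{3,\alpha}}=\infty\qquad\text{for all }\alpha\in(0,1).
\end{equation}
\end{thm}

Some exception is necessary, since Diophantine constants are stable \cite{CZZ}. Note that \eqref{strong} makes the $H^s$ norm unbounded for every $s>9/2$. The theorem shows in particular that the sheared fields of \cite{CHZ} lose their stability in three dimensions.

The growth \eqref{strong} also occurs far from equilibria. A closed magnetic line is \emph{elliptic} if its multipliers lie on the unit circle and differ from $\pm1$. A zero $z$ of $b$ is a \emph{spiral null} if $\nabla b(z)$ has an eigenvalue whose square is not real. Let
\[
\cO_h:=\{b\in\X_h:\ b\text{ has an elliptic line or a spiral null}\}.
\]
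Both conditions are open in the $C^1$ topology.

\begin{thm}\label{T2}
For generic $b\ini\in\cO_h$ and every $u\ini\in\X_0$, either $T^*<\infty$ or \eqref{strong} holds. If $b\ini$ has a spiral null, no genericity is needed and $C^{3,\alpha}$ can be replaced by $C^{1,\alpha}$.
\end{thm}

This follows from a statement that involves no evolution equation. By an \emph{isotopy} we mean a continuous path $(\Psi_t)_{t\ge0}$ of smooth volume preserving diffeomorphisms with $\Psi_0=\mathrm{Id}$. Let $\cR_{\alpha,M}$ be the set of $b\in\X_h$ for which there are an isotopy, times $t_n\to\infty$ and an equilibrium $B$ such that
\[
\sup_{t\ge0}\|(\Psi_t)_*b\|_{C^{3,\alpha}}\le M,\qquad (\Psi_{t_n})_*b\to B\quad\text{in }C^3 .
\]
No bound on $\Psi_t$ is assumed.

\begin{thm}\label{T3}
For all $\alpha\in(0,1)$ and $M>0$, the set $\cR_{\alpha,M}\cap\cO_h$ is nowhere dense in $\X_h$.
\end{thm}

\begin{rem}
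Theorems \ref{T1} and \ref{T2} hold, with the same proofs, for smooth solutions of \eqref{MRE}. For $\gamma>5/2$ the alternative $T^*<\infty$ is then absent.
\end{rem}

\begin{rem}
For \eqref{MHD} we do not decide between blow-up and growth in infinite time, and we do not prove that the current density becomes unbounded. Constant fields that are neither resonant nor Diophantine are not treated. Fields with an elliptic line are $C^1$-dense among divergence-free fields on $\T^3$ \cite{BD,AB}, but we do not know whether $\cO_0$ is dense in $\X_0$. If it is, Theorem \ref{T2} applies to generic data of zero mean and \eqref{strong} holds for Beltrami fields too.
\end{rem}

\subsection{Strategy of the proof}
Suppose that $\cR_{\alpha,M}$ is dense in an open set of fields with an elliptic line. This set contains fields that are integrable near the line. Their rotation number is a function $\rho$ of the enclosed flux, and $\rho$ can be perturbed freely.

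First we show that the nearby magnetic surfaces stay under control, however wild $\Psi_t$ is. The $C^{3,\alpha}$ bound gives a uniform twist near the transported line. This forces the surfaces to remain uniformly Lipschitz graphs, and in the limit we obtain an equilibrium with the same profile $\rho$.

Next we break the resonant surfaces before taking the limit. This forces the pressure and the ratio of $\curl B$ to $B$ to be constant near the line. The idea that non-degenerate closed lines destroy first integrals goes back to Poincar\'e, and is used for \eqref{MHS} in \cite{Grad,EP}. Our closed lines become degenerate in the limit, so we need a consequence of non-degeneracy that is a closed condition (Lemma \ref{rigid}).

Elliptic regularity then bounds every derivative of $\rho$ at the line, which is impossible on an open set of smooth profiles. This proves Theorem \ref{T3}.

For Theorem \ref{T1} we show that every equilibrium which is not an eigenfield of $\curl$ lies in the closure of $\cO_h$. We use no classification by symmetry, which would be unavailable in view of the non-symmetric equilibria of \cite{GLT}. Beltrami fields are handled by counting normal form invariants.

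\section{Notations}

For a vector field $v$ we write $\varphi_s$ for its flow and $\beta_v:=i_v(dx_1\wedge dx_2\wedge dx_3)$ for its flux form. The field is divergence-free if and only if $\beta_v$ is closed. Two such fields have the same mean if and only if their flux forms differ by an exact form.

A \emph{closed line} is a non-constant periodic orbit. If it passes through $z$ with minimal period $T$, the monodromy $\nabla\varphi_T(z)$ has eigenvalues $1,\mu,\mu^{-1}$, and $\mu^{\pm1}$ are the multipliers. The line is \emph{hyperbolic} if $|\mu|\ne1$.

The return map $P$ to a transversal disc $\Sigma$ preserves the area form $\beta_v|_\Sigma$. A \emph{chart} is a coordinate $\zeta=x+iy$ on $\Sigma$, centered at $z$, in which this form is $dx\wedge dy$. We set $I:=\pi|\zeta|^2$ and $\theta:=\arg\zeta/2\pi\in\R/\Z$, so that the area form is $dI\wedge d\theta$.

We use two classical results; see \cite{SM,Mos}.

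\emph{Birkhoff normal form.} Let the line be elliptic, let $P\in C^{2N+1}$, and assume that $\mu$ is not a root of unity of order at most $2N+2$. Then in a suitable chart $P$ has the same $(2N+1)$-jet as
\begin{equation}\label{BNF}
(\theta,I)\mapsto(\theta+\pi_N(I),I),\qquad \pi_N(I)=\omega+\tau I+\dots,
\end{equation}
with $\pi_N$ a polynomial of degree $N$. This polynomial, with $\omega$ taken modulo $1$, is independent of the section and the chart, and depends continuously on the jet of $P$. We call $\omega$ the \emph{rotation} and $\tau$ the \emph{twist}. The period, the rotation and the twist are invariant under volume preserving push-forwards.

\emph{Moser's twist theorem.} Let smooth area preserving maps $P_j$ of a disc into the plane converge in $C^\infty$ to a map of the form $(\theta+\rho(I),I)$ with $\rho'\neq0$. If $\rho(A)$ is Diophantine, then for large $j$ the map $P_j$ has a smooth invariant curve with rotation number $\rho(A)$. These curves converge to $\{I=A\}$ in $C^1$.

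\section{Preliminary results}

\subsection{Limits}

\begin{lem}\label{limit}
Let $(u,b)$ be a global smooth solution of \eqref{MHD} with $u\ini\in\X_0$, or of \eqref{MRE}, with $b$ bounded in $C^1$. If $t_n\to\infty$ and $b(t_n)\to B$ in $C^1$, then $B$ is an equilibrium.
\end{lem}

\begin{proof}
In both cases the energy identity gives $\int_0^\infty\|u\|_{L^2}^2\,dt<\infty$. Since $\partial_tb=\curl(u\times b)$, we have $b(t_n+s)\to B$ in $H^{-1}$, uniformly for $s\in[0,1]$. By the $C^1$ bound the convergence is also uniform in $x$.

Test the equation for $u$ with $\chi(t-t_n)\phi(x)$, where $\phi$ is smooth and divergence-free, $\chi\in C_c^\infty(0,1)$ and $\int\chi=1$. All terms containing $u$ tend to zero. Hence $\int B\otimes B:\nabla\phi=0$.
\end{proof}

\begin{lem}\label{collapse}
Let $v_n\to v$ in $C^1$ and $z_n\to z$. Suppose that $z_n$ lies on a closed line of $v_n$ with period $T_n\to T>0$ and multipliers tending to $\mu^{\pm1}$, where $\mu\ne1$. Then $z$ lies on a closed line of $v$ with period $T$ and multipliers $\mu^{\pm1}$.
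\end{lem}

\begin{proof}
We have $\varphi_T(z)=z$, and $1$ is a simple eigenvalue of $\nabla\varphi_T(z)$.

Suppose that $v(z)=0$ and set $L_0=\nabla v(z)$. The lines then shrink to $z$, so their velocities have zero integral over a period. Along a subsequence, these velocities divided by $|v_n(z_n)|$ converge to $e^{sL_0}w$, where
\[
|w|=1,\qquad e^{TL_0}w=w,\qquad \int_0^Te^{sL_0}w\,ds=0.
\]
By simplicity $w$ is a real eigenvector of $L_0$, so $L_0w=0$ and the integral equals $Tw\neq0$. Therefore $v(z)\ne0$.

Suppose that the minimal period of $z$ is $T/k$ with $k\ge2$. By the implicit function theorem, the nearby return maps of $v_n$ and their $k$-th iterates each have exactly one fixed point. These points coincide, so $T_n$ is not minimal.
\end{proof}

\subsection{Perturbations}

\begin{lem}\label{pert}
Let $b\in\X_h$ have a closed line with section $\Sigma$ and return map $P$. If $\Sigma$ and $s_0$ are small, the following hold.
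\begin{enumerate}
\item[(i)] For $H\in C_c^\infty(\Sigma\times(0,s_0))$ there is $b_H\in\X_h$ whose return map is $P\circ\phi_H$, where $\phi_H$ is the Hamiltonian flow of $H$ from $0$ to $s_0$. It equals $b$ near $\Sigma$ and outside the flow box of length $s_0$ over $\Sigma$, and $\|b_H-b\|_{C^k}\le C_k\|H\|_{C^{k+1}}$.
\item[(ii)] If the line is not hyperbolic, an arbitrarily small such perturbation makes it elliptic with irrational rotation.
\item[(iii)] If it is elliptic with irrational rotation, then after an arbitrarily small such perturbation the return map equals $(\theta+\rho(I),I)$ near the origin of some smooth chart. Here $\rho(0)$ is irrational and $\rho'(0)\ne0$.
\end{enumerate}
For $b\in C^r$, statements (i) and (ii) hold with $b_H\in C^{r-1}$ and $k\le r-1$.
\end{lem}

\begin{proof}
In the flow box coordinates $(\zeta,s)$ we have $b=\partial_s$ and $\beta_b=dx\wedge dy$. Adding the exact form $dH\wedge ds$ to $\beta_b$ gives the field $\partial_s+H_y\partial_x-H_x\partial_y$. This proves (i).

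For (ii) take $H$ quadratic near $\zeta=0$. Every matrix in $SL_2(\R)$ with trace in $[-2,2]$ is a limit of elliptic matrices with irrational rotation.

For (iii) fix $k$, take $N>k$, and let $R$ be the map \eqref{BNF}. Then $\phi=P^{-1}\circ R$ preserves area and $\phi(\zeta)=\zeta+O(|\zeta|^{2N+2})$. The isotopy $\phi(s\zeta)/s$, $s\in[0,1]$, is generated by a smooth Hamiltonian of size $O(|\zeta|^{2N+3})$. Reparametrize it in $s$ and cut it off at $|\zeta|\sim\varepsilon$. Its $C^{k+1}$ norm tends to zero with $\varepsilon$, and the new return map equals $R$ near the origin. If $\pi_N'(0)=0$, apply (i) again with $H$ a small multiple of $I^2$ near the origin.
\end{proof}

\subsection{Two properties of equilibria}
The first is an elementary remark, in the spirit of \cite{PNSP}.

\begin{lem}\label{spiral}
An equilibrium has no spiral null.
\end{lem}

\begin{proof}
The field $(B\cdot\nabla)B$ is a gradient. At a zero $z$ of $B$ it is differentiable, with derivative $(\nabla B(z))^2$. Its circulation on small circles about $z$ vanishes, so this matrix is symmetric and has real eigenvalues.
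\end{proof}

Let $B\in C^2$ and $J:=\curl B$. Let $B(w)\ne0$ and $\varphi_T(w)=w$, where $T>0$ need not be minimal. Set
\[
\cM:=\nabla\varphi_T(w),\qquad \mathcal N:=\nabla J(w)-\frac{J(w)\cdot B(w)}{|B(w)|^2}\,\nabla B(w).
\]
We call $(w,T)$ \emph{rigid} if $J(w)\times B(w)=0$ and the matrices $\mathcal N$ and $\cM-\cM^{-1}$ are linearly dependent. Rigidity is preserved under limits of $(B,w,T)$ in $C^2\times\T^3\times(0,\infty)$, provided that the limit field does not vanish at the limit point.

\begin{lem}\label{rigid}
If $B\in C^2$ is an equilibrium and $\cM$ has three distinct eigenvalues, then $(w,T)$ is rigid.
\end{lem}

\begin{proof}
The curl of \eqref{MHS} gives $[J,B]=0$, that is, $J\circ\varphi_s=(\nabla\varphi_s)J$. Hence $\cM J(w)=J(w)$, and so $J(w)=\lambda_0B(w)$ for some $\lambda_0\in\R$.

The field $Y=J-\lambda_0B$ is divergence-free, invariant under the flow, and zero along the line. Therefore $\mathcal N=\nabla Y(w)$ is traceless, annihilates $B(w)$ and commutes with $\cM$. In an eigenbasis of $\cM$, both $\mathcal N$ and $\cM-\cM^{-1}$ are multiples of $\mathrm{diag}(0,1,-1)$.
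\end{proof}

\section{Transport of magnetic surfaces}\label{Stransport}

Fix $\alpha$, $M$ and a compact box $Q\subset(0,\infty)\times\R\times\R$ of triples $(T,\omega,\tau)$. We assume that on $Q$ we have $\tau\ne0$ and $e^{2\pi i\omega}$ is not a root of unity of order at most $4$. Let $\cK$ be the set of triples $(v,z,e)$ such that:
\begin{itemize}
\item $v$ is divergence-free and $\|v\|_{C^{3,\alpha}}\le M$;
\item $z$ lies on an elliptic line of $v$ whose period, rotation and twist belong to $Q$;
\item $e$ is a unit vector orthogonal to $v(z)$.
\end{itemize}
By the Arzel\`a--Ascoli theorem and Lemma \ref{collapse}, $\cK$ is compact in $C^3\times\T^3\times S^2$. In particular, $|v|$ is uniformly bounded below on these lines, and they have tubular neighborhoods of uniform size.

\subsection{Standard charts}
Given $(v,z,e)\in\cK$, take as section the plane through $z$ orthogonal to $v(z)$. Let $(\xi_1,\xi_2)$ be positively oriented orthonormal coordinates on it, with first axis $e$, and let $\nu=v(z)/|v(z)|$. Then $(\xi_1,\int_0^{\xi_2}v\cdot\nu)$ is a chart of class $C^{3,\alpha}$.

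We bring the linear part of $P$ to a rotation by a positive symmetric symplectic matrix. We then remove the non-resonant terms of order two and three by flows of polynomial Hamiltonians without resonant part. These choices are unique, and we call the result the \emph{standard chart}.

The standard chart depends only on $z$, $e$, the restriction of $v$ to the plane and the $3$-jet of $P$. It is bounded in $C^{3,\alpha}$ and depends continuously on $(v,z,e)$ in $C^3$. For smooth fields it also depends continuously in $C^\infty$.

In this chart $P(\zeta)=e^{2\pi i(\omega+\tau I)}\zeta+R(\zeta)$, where $|R|+|\zeta||\nabla R|\le C|\zeta|^{3+\alpha}$. Hence there are $I_0,L>0$, depending only on $\alpha,M,Q$, such that for $0<I\le I_0$
\begin{equation}\label{polar}
P(\theta,I)=\big(\theta+\omega+\tau I+O(I^{1+\alpha/2}),\ I+O(I^{2+\alpha/2})\big),
\end{equation}
and the Jacobian matrix $(a_{ij})$ of $P$ in the variables $(\theta,I)$ satisfies
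\begin{equation}\label{twist}
a_{11},a_{22}\le2,\qquad a_{12}\operatorname{sign}\tau\ge 2/L .
\end{equation}
We extend $P$ to $I=0$ by \eqref{polar}, and compute rotation numbers with the lift given there.

A \emph{graph} is a curve $I=g(\theta)$ with $0\le g\le I_0$. Its \emph{area} is $\int_0^1g$ and its \emph{height} is $\max g$. The next lemma is the easy part of Birkhoff's theorem on invariant curves; see \cite{Her}.

\begin{lem}\label{slope}
An invariant $C^1$ graph with $g>0$ and area $A$ satisfies $|g'|\le L$. Its height is at most $\max(2A,\sqrt{LA})$.
\end{lem}

\begin{proof}
Let $s$ and $s'$ be the slopes at a point and at its image. Both $P$ and $P^{-1}$ preserve the orientation of the graph, and $\det(a_{ij})=1$. Therefore
\begin{equation}\label{positive}
a_{11}+a_{12}s>0,\qquad a_{22}-a_{12}s'>0.
\end{equation}
With \eqref{twist}, these bound the slope from both sides. A non-negative $L$-Lipschitz function on $\R/\Z$ with maximum $g_*$ has integral at least $\min(g_*/2,\,g_*^2/L)$, which gives the height.
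\end{proof}

We fix $A_*>0$ with $\max(2A_*,\sqrt{LA_*})\le I_0/2$.

\subsection{Isotopies}
Let $(v,z,e)\in\cK$ with $v$ smooth, and let $\Psi_t$ be an isotopy such that $v_t:=(\Psi_t)_*v$ has $C^{3,\alpha}$ norm at most $M$ for all $t$. Put $z_t=\Psi_t(z)$ and choose $e_t$ continuously, with $e_0=e$. Then $(v_t,z_t,e_t)\in\cK$. Let $P_t$ be the return map in the standard chart.

\begin{prop}\label{transport}
Let $\Gamma$ be an invariant $C^1$ graph of $P_0$, with $g>0$ and area at most $A_*$, bounding a closed disc $D$. There is a continuous family of area preserving $C^1$ embeddings $G_t:D\to\{I\le I_0/2\}$, $t\geq 0$, such that
\[
G_0=\mathrm{Id},\qquad G_t(0)=0,\qquad G_t\circ P_0=P_t\circ G_t .
\]
Moreover, $G_t$ maps each invariant $C^1$ graph in $D\setminus\{0\}$ to an invariant $L$-Lipschitz graph with the same area and rotation number.
\end{prop}

\begin{proof}
For nearby times $t,t'$ define $G_{t,t'}$ on $\{I\le3I_0/4\}$ as follows. Take a point of the section at time $t$ and apply $\Psi_{t'}\circ\Psi_t^{-1}$. Then slide it for a short time along the line of $v_{t'}$ to the section at time $t'$.

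This map fixes the origin and conjugates $P_t$ to $P_{t'}$. It preserves area, because both operations preserve the flux form. These maps compose in the obvious way. They tend to the identity in $C^1$ as $|t-t'|\to0$, uniformly on bounded time intervals. We define $G_t$ by composing them.

Suppose that $G_t$ is defined and $G_t(\Gamma)$ is a graph for all $t<t_*$. By Lemma \ref{slope}, this graph has slope at most $L$ and height at most $I_0/2$. Hence $G_t(D)\subset\{I\le I_0/2\}$, and the composition can be continued beyond $t_*$.

The curves $G_t(\Gamma)$ avoid the origin and vary continuously in $C^1$. Thus $G_{t_*}(\Gamma)$ is a graph of slope at most $L$, and $G_t(\Gamma)$ remains a graph slightly after $t_*$. So $G_t$ is defined for all $t$.

The same continuity argument applies to any other invariant $C^1$ graph in $D\setminus\{0\}$. Rotation numbers are preserved because, by continuity in $t$, the maps $G_t$ conjugate the lifts as well.
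\end{proof}

\section{Proof of Theorems \ref{T3} and \ref{T2}}

\begin{proof}[Proof of Theorem \ref{T3}]
Suppose that $\cR:=\cR_{\alpha,M}$ is dense in a non-empty open set $\cU\subset\cO_h$. Then every element of $\cU$ has $C^{3,\alpha}$ norm at most $M$.

The eigenvalues at a null are preserved by push-forwards and pass to $C^1$ limits. By Lemma \ref{spiral}, no element of $\cR$ has a spiral null. Since this condition is open, no element of $\cU$ has one, so each has an elliptic line. We derive a contradiction in five steps.

\medskip\noindent\underline{\em Step 1.} A family of integrable fields.

By Lemma \ref{pert}, some $b\in\cU$ has an elliptic line through a point $z$ with the following property. The return map on the plane orthogonal to $b(z)$ equals $(\theta+\rho(I),I)$ near the origin of a smooth chart, with $\omega:=\rho(0)$ irrational and $\rho'(0)\ne0$.

Let $Q$ be a small box containing the period, rotation and twist of this line in its interior. Fix $e$, so that $(b,z,e)\in\cK$. The integrable chart and the standard chart differ by a smooth map whose linear part is a rotation. We can therefore fix $A_1\in(0,A_*/2)$ such that:
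\begin{itemize}
\item the return map is integrable and $\rho'\ne0$ for $I\le2A_1$;
\item the invariant circles of area at most $2A_1$ are graphs in the standard chart;
\item $\rho(A_1)$ is Diophantine.
\end{itemize}

Let $\sigma$ be smooth on $[0,\infty)$, supported in $[0,A_1/2]$, with $\sigma(0)=\sigma'(0)=0$. Apply Lemma \ref{pert}(i) with a Hamiltonian proportional to $\int_I^\infty\sigma$. We obtain a field $\tilde b$ with the same invariant circles and with profile $\tilde\rho=\rho+\sigma$. The central line, its period, rotation and twist, and the standard chart are unchanged.

We call $\tilde\rho$ \emph{admissible} if $\tilde b\in\cU$ and $\tilde\rho'\neq0$ on $[0,2A_1]$. We will prove that there are constants $C_n$ such that
\begin{equation}\label{goal}
|\tilde\rho^{(n)}(0)|\le C_n\qquad\text{for all $n$ and all admissible $\tilde\rho$.}
\end{equation}
Below, \emph{uniform} means independent of $\tilde\rho$.

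\medskip\noindent\underline{\em Step 2.} An equilibrium with profile $\tilde\rho$.

Fix an admissible $\tilde\rho$. We claim that there is $(B,z',e')\in\cK$, with $B$ an equilibrium and with rotation $\omega$, whose return map $P$ has the following properties.
\begin{itemize}
\item[(A)] There are disjoint invariant $L$-Lipschitz graphs $\Gamma_A$, $0\le A\le A_1$, depending continuously on $A$, with area $A$ and rotation number $\tilde\rho(A)$. They fill the closed disc $D$ bounded by $\Gamma_{A_1}$, and $\Gamma_0=\{I=0\}$.
\item[(B)] If $0<A<A_1$ and $\tilde\rho(A)$ is rational with denominator $q$, then $\Gamma_A$ contains a point $w$ with $P^q(w)=w$. If $T$ is the time of these $q$ returns, $(w,T)$ is rigid.
\end{itemize}

Enumerate the rationals $r_1,r_2,\dots$ in $\tilde\rho((0,A_1))$. The invariant torus of $\tilde b$ with rotation number $r_i$ consists of closed lines with both multipliers equal to $1$. Choose one such line for each $i$.

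For each $j$, Lemma \ref{pert}(ii) makes the first $j$ of them elliptic, by arbitrarily small perturbations with disjoint supports. Elliptic lines persist, and $\cR$ is dense in $\cU$. So there are $b^j\in\cR$ with $b^j\to\tilde b$, whose return maps have, for $i\le j$, an elliptic periodic point with rotation number $r_i$. As $j\to\infty$, this point tends to the circle of area $\tilde\rho^{-1}(r_i)$. The central line also persists, and gives triples in $\cK$ converging to $(\tilde b,z,e)$.

Let $\mathcal A$ be a countable dense subset of $(0,A_1]$, containing $A_1$, on which $\tilde\rho$ is Diophantine. By Moser's theorem, for $A\in\mathcal A$ and $j$ large, the return map of $b^j$ has a smooth invariant graph with rotation number $\tilde\rho(A)$. Its area tends to $A$ as $j\to\infty$.

Apply Proposition \ref{transport} to the isotopy that places $b^j$ in $\cR$, with $\Gamma$ the graph corresponding to $A_1$. Then let $t=t_n\to\infty$ along a subsequence. By compactness we obtain a triple in $\cK$ whose field $B^j$ is an equilibrium. Its return map has invariant $L$-Lipschitz graphs with the same areas and rotation numbers as those of $b^j$. Below the outermost graph it also has the limits of the periodic points, with unchanged rotation numbers and multipliers. By Lemma \ref{rigid}, these points are rigid.

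Now let $j\to\infty$ along a diagonal subsequence. We obtain $(B,z',e')\in\cK$, the graphs $\Gamma_A$ for $A\in\mathcal A$, and for each $i$ a rigid periodic point in $D$ with rotation number $r_i$.

Invariant graphs with different rotation numbers are disjoint, so the $\Gamma_A$ are ordered by area. For any $A\in(0,A_1)$, their monotone limits from below and from above are Lipschitz graphs of area $A$. These two limits therefore coincide, and define $\Gamma_A$. Likewise $\Gamma_A$ tends to $\{I=0\}$ as $A\to0$. This gives (A).

Since $\tilde\rho$ is injective, a periodic point in $D$ with rotation number $r_i$ lies on the graph with that rotation number. This gives (B).

\medskip\noindent\underline{\em Step 3.} The field $B$ has constant proportionality factor near the line.

A continuous function on $D$ that is invariant under $P$ is constant on each $\Gamma_A$ with irrational rotation number. Indeed, all orbits on such a curve accumulate on the same minimal set. By continuity, the function is constant on every $\Gamma_A$.

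This applies to the pressure, since $B\cdot\nabla p=0$. At a rigid point $\nabla p=0$. By (B) and compactness, every value of $p$ on $D$ is a critical value of $p|_D$. This function is $C^2$, so its critical values form a null set by Sard's theorem. Thus $p$ is constant on $D$, and hence on the solid torus $W$ swept by the lines through $D$.

It follows that on $W$
\[
\curl B=\lambda B,\qquad B\cdot\nabla\lambda=0,\qquad \lambda=\frac{\curl B\cdot B}{|B|^2}\in C^2 .
\]
Suppose that $\lambda$ is not constant. The critical values of $\lambda|_D$ form a compact null set. So there is $A\in(0,A_1)$, with $\tilde\rho(A)$ rational, such that $\Gamma_A$ lies in a regular level set of $\lambda|_D$. In particular, $\Gamma_A$ is a $C^1$ graph.

Let $w$ and $q$ be as in (B). Along the orbit of $w$ use the frames $(1,s),(0,1)$, where $s$ is the slope of $\Gamma_A$. In these frames each $DP$ is upper triangular. Its diagonal entries are positive by \eqref{positive}, and its off-diagonal entry $a_{12}$ has a fixed sign by \eqref{twist}. Hence $DP^q(w)$ has a non-zero off-diagonal entry.

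Also, $DP^q(w)$ preserves $d\lambda$ and has determinant one, so both diagonal entries equal $1$. Consequently $\cM-\cM^{-1}$ induces a non-zero map on $\R^3/\R B(w)$.

On the other hand, $\mathcal N=B(w)\otimes\nabla\lambda(w)$ is non-zero and has range $\R B(w)$. The two matrices are therefore independent, which contradicts (B). We conclude that $\lambda$ is constant on $W$.

\medskip\noindent\underline{\em Step 4.} Proof of \eqref{goal}.

We first show that $W$ has uniform size. Choose an integer $k$ with $k|\rho(A_1)-\omega|\ge2$. By \eqref{polar}, there is a uniform $c>0$ such that orbits starting in $\{I\le c\}$ satisfy $|\theta_k-\theta_0-k\omega|<1$. On $\Gamma_{A_1}$ we have $|\theta_k-\theta_0-k\rho(A_1)|<1$, because $\tilde\rho(A_1)=\rho(A_1)$. Thus $D\supset\{I\le c\}$, and $W$ contains a tube of uniform radius around the central line.

In this tube $\Delta B=-\lambda^2B$, with $\lambda$ uniformly bounded. Interior elliptic estimates bound all derivatives of $B$ uniformly in a smaller tube. So $P$ is smooth near the origin, with uniformly bounded jets. Since $\omega$ is a fixed irrational number, each polynomial $\pi_N$ in \eqref{BNF} has uniformly bounded coefficients.

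It remains to compare $\pi_N$ with $\tilde\rho$. Let $N\ge2$. In the normal form chart,
\[
P(\theta,I)=\big(\theta+\pi_N(I)+O(I^N),\ I+O(I^{N+1})\big).
\]
As $A\to0$, the curve $\Gamma_A$ shrinks to the origin. It meets the circle $\{I=A\}$ of this chart, since both surround the origin and enclose the same area. Start an orbit at a common point, and let $k$ be the integer part of $A^{-N/2}$. During the first $k$ steps we have $|I-A|\le CA^{N/2+1}$, and therefore
\[
|\theta_k-\theta_0-k\pi_N(A)|\le Ck\,(A^N+A^{N/2+1}).
\]
The orbit lies on $\Gamma_A$, and the lifted angles of the two charts differ by a bounded amount. Hence $|\theta_k-\theta_0-k\tilde\rho(A)|\le C$, and so
\[
\tilde\rho(A)-\pi_N(A)=O(A^{N/2}).
\]
With $N=2n+2$ we get $\tilde\rho^{(n)}(0)=\pi_N^{(n)}(0)$, which proves \eqref{goal}.

\medskip\noindent\underline{\em Step 5.} Conclusion.

The set $\cU$ contains a $C^k$-ball of $\X_h$ around $b$, for some $k$. Fix $n>k+1$ and let
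\[
\sigma(I)=\varepsilon^{-1/2}I^n\chi(I/\varepsilon),
\]
where $\chi$ is a cut-off function equal to $1$ near $0$. The corresponding Hamiltonian has $C^{k+1}$ norm $O(\varepsilon^{n-k/2})$, and $\sigma'\to0$ uniformly as $\varepsilon\to0$. So $\rho+\sigma$ is admissible for small $\varepsilon$. But $\sigma^{(n)}(0)=n!\,\varepsilon^{-1/2}$, which contradicts \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Theorem \ref{T3}, a generic $b\ini\in\cO_h$ belongs to none of the sets $\cR_{1/i,M}$ with integers $i\ge2$ and $M\ge1$. Suppose that the solution is global and bounded in some $C^{3,\alpha}$. Then $b(t_n)$ converges in $C^3$ along some sequence $t_n\to\infty$, and the limit is an equilibrium by Lemma \ref{limit}. By \eqref{basic}, $b\ini$ belongs to one of these sets, a contradiction.

If $b\ini$ has a spiral null, a bound in $C^{1,\alpha}$ gives in the same way an equilibrium with a spiral null. This contradicts Lemma \ref{spiral}.
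\end{proof}

\section{Proof of Theorem \ref{T1}}

\subsection{Creating elliptic lines}
We need to allow finite regularity here, because the results will be applied to limits of solutions.

\begin{lem}\label{integral}
Let $m\ge1$. Let $B\in C^{m+5}$ be divergence-free, with mean $h$ and with a non-constant first integral $f\in C^{m+3}(\T^3)$. Then $B$ is a limit in $C^m$ of elements of $\cO_h$.
\end{lem}

\begin{proof}
Let $S$ be a component of a non-empty regular level set $\{f=c\}$, and let $\varpi$ be the projection of a collar onto $S$. In the collar $\beta_B=df\wedge\eta$ for some $1$-form $\eta$, whose restriction to $S$ is closed.

Choose an arbitrarily small closed $1$-form $\eta'$ on $S$ such that $\eta+\eta'$ has rational periods and is not identically zero. Let $\chi$ be supported near $c$, with $\chi'(c)=1$. Add to $\beta_B$ the exact form $d(\chi(f)\varpi^*\eta')$, extended by zero outside the collar. The resulting field $B_1\in C^{m+2}$ is close to $B$, has mean $h$, and still preserves $f$.

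On $S$ we have $\eta+\eta'=d\Theta$ for a non-constant map $\Theta$ to a circle. The field $B_1$ is tangent to the levels of $\Theta$, and vanishes on $S$ only where $d\Theta$ does. A component of a regular level of $\Theta$ is therefore a closed line. Its monodromy preserves $df\neq0$, so both multipliers equal $1$.

Lemma \ref{pert}(ii) makes this line elliptic. Finally, mollification preserves the divergence, the mean and the existence of an elliptic line.
\end{proof}

We will also use the following remark. Let $z$ be a null of $B$. Any small traceless change of $\nabla B(z)$ can be realized by adding the curl of a cut-off quadratic field. If the eigenvalues of $\nabla B(z)$ are not real and distinct, an arbitrarily small such change makes $z$ a spiral null.

\begin{prop}\label{closure}
Let $m\geq1$, and let $B\in C^{m+5}$ be an equilibrium with mean $h$ such that $\curl B$ is not a constant multiple of $B$. Then $B$ is a limit in $C^m$ of elements of $\cO_h$.
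\end{prop}

\begin{proof}
If $p$ is not constant, apply Lemma \ref{integral} with $f=p$. Otherwise $J=\curl B$ satisfies $J=\lambda B$ where $B\ne0$. By the preceding remark, we may assume that the eigenvalues at every null are real and distinct.

Then $\nabla B$ has rank at least two at each null. Near it, two components, say $B_1$ and $B_2$, have independent differentials. From $J_1B_2=J_2B_1$ we see that $J_1$ vanishes on the hypersurface $\{B_1=0\}$. Hence $\lambda=J_1/B_1$ extends across it with class $C^{m+3}$.

Thus $\lambda\in C^{m+3}(\T^3)$ and $B\cdot\nabla\lambda=\dive J=0$. By assumption $\lambda$ is not constant, so Lemma \ref{integral} applies with $f=\lambda$.
\end{proof}

\subsection{Invariants of hyperbolic orbits}
Fix $N\ge1$. We call $(v,z)$ a \emph{marked field} if $v$ is divergence-free and one of the following holds.
\begin{itemize}
\item[(a)] The point $z$ is a null with real eigenvalues $\mu_1<\mu_2<\mu_3$, and $\sum k_i\mu_i\ne0$ for all $k\in\Z^3\setminus\Z(1,1,1)$ with $\sum|k_i|\le3N+2$.
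\item[(b)] The point $z$ lies on a hyperbolic line.
\end{itemize}
Both situations persist, with a unique continuation, under small perturbations of $v$.

\begin{lem}\label{moduli}
There is a function $\kappa(v,z)\in\R^N$ on marked fields of class $C^{3N+1}$ with the following properties. It is invariant under volume preserving push-forwards, continuous in $C^{3N+1}$, and smooth along smooth finite-dimensional families. Near any smooth marked field, it defines by continuation an open map from a neighborhood in $\X_h$ to $\R^N$.
\end{lem}

\begin{proof}
We use the formal normal forms in the volume preserving class \cite{Bro,SM}. In case (a), let $\Pi=x_1x_2x_3$. In suitable volume preserving coordinates, $v$ has the same $(3N+1)$-jet as
\[
\sum_i x_i\,a_i(\Pi)\,\partial_i,\qquad a_i(0)=\mu_i,\qquad \sum_ia_i=0 .
\]
In case (b), let $\Pi=xy$. In a suitable chart, the return map has the same $(2N+1)$-jet as
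\[
\big(x\,a_1(\Pi),\ y/a_1(\Pi)\big),\qquad |a_1(0)|>1 .
\]
The $a_i$ are polynomials of degree $N$, obtained from the jet by solving finitely many non-degenerate linear equations. Let $\kappa$ consist of the coefficients of $\Pi,\dots,\Pi^N$ in $a_1$.

A change of coordinates between two such normal forms commutes, at the level of jets, with their linear part. Indeed, the linear part gives the semisimple part of the Jordan decomposition of the action on jets. So the change multiplies each coordinate by a function $g_i(\Pi)$. With $G=\prod g_i$, its Jacobian is $G+\Pi G'$. This equals $1$, so $G=1$ and $\Pi$ is preserved, up to the order considered. Since the normal forms also preserve $\Pi$, the $a_i$ are unchanged. Thus $\kappa$ is well defined and invariant, and its regularity follows from the construction.

For openness in case (a), add the divergence-free field $\sum_{n=1}^Ns_n\Pi^n(x_1\partial_1-x_2\partial_2)$, localized by cutting off a primitive of its flux form. This changes $\kappa$ by $(s_1,\dots,s_N)$. In case (b), apply Lemma \ref{pert}(i) with the Hamiltonian $\sum_{n=1}^Ns_n\Pi^{n+1}$ near the origin. This multiplies $a_1$ by $\exp(\sum(n+1)s_n\Pi^n)$. In both cases $\kappa$ covers a neighborhood of its original value.
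\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{T1}]
If $B$ lies in the closure of $\cO_h$, each of its neighborhoods meets $\cO_h$ in a non-empty open set. Theorem \ref{T2} then gives the alternative with \eqref{strong}, which implies \eqref{weak} with $m=4$.

By Proposition \ref{closure}, this covers every $B$ whose curl is not a constant multiple of $B$. If $\curl B=0$, then $B$ is constant, and by assumption $k\cdot B=0$ for some $k\in\Z^3\setminus\{0\}$. Lemma \ref{integral} with $f=\cos(k\cdot x)$ covers this case too.

It remains to treat a Beltrami field $B$ outside the closure of $\cO_0$. Let $E$ be the eigenspace of $\curl$ containing $B$. It is finite-dimensional, and we set $N=\dim E+1$.

\medskip\noindent\underline{\em Step 1.} Nearby equilibria belong to $E$.

Choose $m_0\ge1$ and $\delta>0$ such that no element of $\cO_0$ is within $2\delta$ of $B$ in $C^{m_0}$. Let $B'\in C^{m_0+5}$ be an equilibrium of zero mean with $\|B'-B\|_{C^{m_0}}\le\delta$. By Proposition \ref{closure}, $\curl B'$ is a constant multiple of $B'$. If $\delta$ is small, $B'$ is not orthogonal to $B$ in $L^2$, and so $B'\in E$.

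\medskip\noindent\underline{\em Step 2.} There are marked fields arbitrarily close to $B$.

If $B$ has a null, its eigenvalues are real and distinct, since $B$ is not in the closure of $\cO_0$. An arbitrarily small perturbation then gives case (a).

If $B$ has no null, the $1$-form dual to $B$ is a contact form and $B$ is parallel to its Reeb field \cite{EG}. Every Reeb field on a closed three-manifold has a closed orbit, by Taubes' theorem \cite{Tau}. This line is hyperbolic by Lemma \ref{pert}(ii), so we are in case (b).

\medskip\noindent\underline{\em Step 3.} Counting invariants.

Let $Z\subset\R^N$ be the set of values of $\kappa$ on marked fields $(v,z)$ with $v\in E$. By the implicit function theorem, these marked nulls and lines form countably many smooth families parametrized by open subsets of $E$. Since $\dim E<N$, the set $Z$ is contained in a countable union of compact null sets.

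Given a neighborhood of $B$, let $\cU$ be a small open subset of it around a marked field. By Lemma \ref{moduli}, for generic $b\ini\in\cU$ we have $\kappa(b\ini,z)\notin Z$, where $z$ is the continued marked point.

Take such a $b\ini$, and let $m=\max(m_0+6,\,3N+2)$. Suppose that the solution is global and that $\|b(t)-B\|_{C^m}\le\delta$ for all $t$. Along some sequence $t_n\to\infty$ we have $b(t_n)\to B'$ in $C^{m-1}$ and $\Psi_{t_n}(z)\to z'$. By Lemma \ref{limit} and Step 1, $B'\in E$.

The pair $(B',z')$ is marked. In case (a) the eigenvalues are unchanged, and in case (b) we apply Lemma \ref{collapse}. By the invariance and continuity of $\kappa$,
\[
\kappa(b\ini,z)=\kappa(B',z')\in Z .
\]
This contradiction completes the proof.
\end{proof}

\end{document}
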